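\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\rr}{\mathbf{R}}
\newcommand{\zz}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Exp}[1]{\mathrm{e}^{#1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
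\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tV}{\widetilde V}
\newcommand{\tH}{\widetilde H}
\newcommand{\tW}{\widetilde W}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{On the approach to thermal equilibrium\\ in infinite chains of rotators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinite chains of rotators that obey the Gibbs postulate of approach to equilibrium. The dynamics is Newtonian, and the potential is translation invariant, nearest neighbour and of any prescribed finite smoothness. No noise, reservoir or scaling limit is involved. Every ergodic initial state that has finite specific energy and entropy and satisfies a mild positivity condition converges, along a set of times of density one, to the Gibbs state with the same specific energy. This covers quenches and regular product states, arbitrarily far from equilibrium. For these, the specific entropy is constant at finite times and jumps to its equilibrium value in the limit, a scenario put forward by Ruelle (\emph{J.\ Math.\ Phys.}, 1967).
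\end{abstract}

\section{Introduction}

This article is concerned with the Gibbs postulate~\cite{DS78}. It asserts that an infinite Hamiltonian system with no integral of motion other than the energy, started in a reasonable translation-invariant state, locally forgets everything about that state except its energy per particle. Our aim is to exhibit mechanical systems for which this conclusion can be proved. We first recall what is known.

Pozzoli and Raqu\'epas~\cite{PR26} formulated the problem for the finite-range anharmonic crystals of~\cite{LLL77}, and showed that the specific energy and the specific entropy of the evolved state~$\mu_t$ do not depend on~$t$. In their terminology, an initial state has the \emph{property of approach to thermal equilibrium} if the averages $T^{-1}\int_0^T\mu_t\dd t$ have a single limit point and this limit point is a thermal equilibrium state. If the initial state is out of equilibrium, this forces the entropy to jump at infinite time, which is one of the alternatives in a question of Ruelle~\cite{R67}. Whether the property ever holds in a nontrivial way is left open in~\cite{PR26}. Likewise, the structural theory for quantum spin systems in~\cite{JPT24,JPS26} takes the thermodynamic regularity of the limit points as a hypothesis.

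Convergence is known for harmonic crystals~\cite{BPT83,DKS03}, but these have infinitely many integrals of motion and the limit is generally not thermal. For anharmonic systems perturbed by a conservative noise, the stationary states of finite specific entropy are mixtures of Gibbs states~\cite{FFL94}. The noise has been replaced by deterministic chaos in a weak-coupling limit for a finite lattice~\cite{DL11}, and in a scaling limit for an externally forced chain~\cite{CLO23}. Convergence to the infinite-temperature state has been proved for some periodically driven lattices, which do not conserve energy~\cite{Ka26}. We know of no autonomous Hamiltonian lattice with finite-range interactions for which even product states have been shown to thermalize in general. A classification of the stationary states would not be enough. One must also rule out that the system separates into ever larger regions at different temperatures, and that energy escapes into ever rarer sites.

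Our main result, Theorem~\ref{thm:main}, concerns chains with formal Hamiltonian
\[
 H=\sum_{i\in\zz}\Big(\tfrac12|p_i|^2+U(q_i)+V(q_i,q_{i+1})\Big),
\]
where $q_i$ ranges over a flat torus. \emph{For every $k\ge2$ and every torus of dimension at least $8k+26$, there are potentials $U$ and $V$ of class $C^k$, with arbitrarily small norm, such that
\[
 \lim_{T\to\infty}\frac1T\int_0^T\Big|\int f\dd\mu_t-\int f\dd\lambda_\beta\Big|\dd t=0
\]
for every bounded continuous $f$ and every ergodic, non-null initial state $\mu$ of finite specific energy and entropy.} Here $\lambda_\beta$ is the Gibbs state with the same specific energy as~$\mu$. Non-nullness (Definition~\ref{def:adm}) is a lower bound on a one-site conditional density. It holds for product states with a positive continuous density, and for the Gibbs states of any finite-range potential. A single pair $(U,V)$ works for all these states, at all energies. The chains satisfy all the assumptions of~\cite{PR26}.

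We stress the limits of the result. The lattice is one dimensional, the rotators have many components, and the potential is built for the purpose. We obtain no rate of convergence, and we say nothing about the standard rotator or $\varphi^4$ chains.

The on-site potential has a sequence of ever smaller wells. A rotator caught in the $j$-th well stays there, and insulates its two sides from one another, for an extremely long time. On each time scale the chain is therefore cut into long but finite segments, and the ergodic theorem gives most of them the correct energy per particle. This fixes the temperature. The trapped rotator still moves freely in its other angles. There it meets a cloud of very weak scatterers, which make it a source of noise for the segment on its right. This renders the segment almost ergodic, whatever its internal dynamics. Finally, the norm of a time average cannot grow back once it is small, which bridges the gap between one time scale and the next.

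Several ingredients are borrowed. Successive approximation goes back to~\cite{OU41,AK70}. Rare insulating regions are used in~\cite{DHO20} to prove slow transport in disordered chains, and rare chaotic spots act as sources of noise in~\cite{Ba11}. Weak random scatterers are studied in~\cite{KP80}, and we compare them with a Markovian flight in the manner of~\cite{Ga69,LT20}. Comparison of a random perturbation with a Markov process, in both directions of time, also underlies the recent proof of generic ergodicity for conservative $C^1$ diffeomorphisms~\cite{TL26}. The cancellation between forward and backward martingales is in the spirit of~\cite{LZ88}, and the commutator argument along the chain follows~\cite{EPR99}.

\paragraph*{Organization of the article} Section~\ref{sec:prelim} introduces the wells, the admissible states and the dynamics. In Section~\ref{sec:scat}, we add scatterers to a finite chain and find observables whose time averages become small. Section~\ref{sec:erg} deduces approximate ergodicity of the segments. Section~\ref{sec:main} contains the construction of the potential and the main theorem, and Section~\ref{sec:DES} its consequences for dynamical equilibrium states. A coarse-graining lemma is proved in Appendix~\ref{app:ent}.

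\section{Preliminaries}
\label{sec:prelim}

\subsection{State space and potentials}
\label{ssec:space}

Fix integers $k\ge2$ and $n\ge8k+25$. Let $\TT=\rr/\zz$ and $X=\TT^n\times\TT$. Positions and momenta are split accordingly as
\[
 q=(y,u)\in\TT^n\times\TT,\qquad p=(\eta,\zeta)\in\rr^n\times\rr .
\]
The state space is $\Omega=(T^*X)^{\zz}$ with the product topology, and we write $\omega_i=(q_i,p_i)$. The finite chain on the sites $1,\dots,N$ has state space $\Omega_N=(T^*X)^N$, with Lebesgue measure denoted by $\vol$ or $\mathrm d\omega$. For $U\in C^2(X)$ and $V\in C^2(X\times X)$, we set
\[
 W_N=\sum_{i=1}^NU(q_i)+\sum_{i=1}^{N-1}V(q_i,q_{i+1}),\qquad H_N=\sum_{i=1}^N\tfrac12|p_i|^2+W_N,
\]
and $E_0=\frac12|p_0|^2+U(q_0)+V(q_0,q_1)$. After adding a constant to $U$, any such chain satisfies the assumptions of~\cite{PR26}.

We say that $V$ \emph{vanishes on} $J\subset\TT$ if $V(q,q')=0$ whenever $u\in J$ or $u'\in J$. It vanishes \emph{near} $J$ if it vanishes on a neighbourhood of~$J$. We use the same words for functions on~$X$.

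Fix $\epsilon_0\in(0,1)$ and smooth potentials $U_0$, $V_0$ that vanish near $\{0\}$. They may be zero, or arbitrary smooth potentials cut off in a thin slab. Choose $r_1\in(0,\frac14)$ so that they vanish near $[-r_1,r_1]$, and put
\[
 r_j=4^{1-j}r_1,\qquad J_j=[-r_j,r_j],\qquad I_j=(\tfrac12r_j,\tfrac34r_j).
\]
Let $w_j\in C^\infty(\TT)$ be negative on $I_j$ and zero elsewhere, with $\|w_j\|_{C^{k+j}}\le2^{-j}\epsilon_0$. The \emph{$j$-th trap} is
\[
 K_j=\{(u,\zeta):\tfrac12\zeta^2+w_j(u)<0\},
\]
and $a_j>0$ is its area. Multiplying the $w_j$ by small constants, one after the other, we arrange that $a_1\le1$ and
\begin{equation}\label{eq:areas}
 \sum_{i>j}a_i\le\exp(-a_j^{-3})\qquad\text{for all }j\ge1 .
\end{equation}
From now on the on-site potential is the smooth function
\[
 U(q)=U_0(q)+w(u),\qquad w=\sum_{j\ge1}w_j .
\]
Only $V$ remains to be chosen.

\subsection{Gibbs states and admissible states}

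A \emph{state} is a translation-invariant Borel probability measure on~$\Omega$, and ergodicity refers to lattice translations. We write $\mu^N$ for the marginal of $\mu$ on~$\Omega_N$. If $\int|p_0|^2\dd\mu<\infty$, we say that $\mu$ has finite specific energy. Its specific entropy is then $s(\mu)=\lim_NN^{-1}S(\mu^N)\in[-\infty,\infty)$, where $S(\rho\dd\omega)=-\int\rho\ln\rho\dd\omega$ and $S=-\infty$ for measures without a density.

\begin{definition}[Admissible states]\label{def:adm}
A state $\mu$ is \emph{non-null} if there are $c>0$ and an event $B\in\sigma(\omega_i:i<0)$ with $\mu(B)>0$ such that, on $B$, the conditional law of $(u_0,\zeta_0)$ given $(\omega_i)_{i<0}$ dominates $c$ times Lebesgue measure on $[-c,c]^2$. It is \emph{admissible} if it is ergodic and non-null, has finite specific energy, and satisfies $s(\mu)>-\infty$.
\end{definition}

\begin{example}\label{ex:adm}
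Admissibility does not depend on $U$ or~$V$. A product state is admissible if its one-site density is continuous and positive, with finite entropy and finite second moment. The Gibbs state of a chain of rotators with any continuous finite-range potential, at any positive temperature, is also admissible.
\end{example}

Let $Z_N(\beta)=\int\Exp{-\beta H_N}\dd\omega$ and $\mathrm d\lambda_{\beta,N}=Z_N(\beta)^{-1}\Exp{-\beta H_N}\dd\omega$. A function $f$ on $\Omega$ is \emph{local} if it depends on finitely many sites. We then write $f_N$ for the arithmetic mean of those translates of $f$ that depend only on the sites $1,\dots,N$.

\begin{lemma}\label{lem:gibbs}
There are a strictly convex analytic function $\beta\mapsto\mathsf p(\beta)$ on $(0,\infty)$ and ergodic states $\lambda_\beta$ with the following properties.
\begin{enumerate}[(i)]
\item Both $Z_N(\beta)\Exp{-N\mathsf p(\beta)}$ and $\mathrm d\lambda_{\beta,N}/\mathrm d\lambda_\beta^N$ lie between positive constants independent of~$N$.
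\item The specific energy $e(\beta):=\int E_0\dd\lambda_\beta$ equals $-\mathsf p'(\beta)$. Every state of finite specific energy satisfies $s(\mu)-\beta\int E_0\dd\mu\le\mathsf p(\beta)$, with equality if and only if $\mu=\lambda_\beta$.
\item For bounded local $f$ and $\delta>0$, there is $c>0$ such that $\lambda_{\beta,N}\{|f_N-\int f\dd\lambda_\beta|>\delta\}\le\Exp{-cN}$ for large~$N$.
\item If $\mu$ is admissible, there is exactly one $\beta>0$ with $e(\beta)=\int E_0\dd\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i)--(iii) are standard consequences of the transfer-operator method; see~\cite{Geo} for background. The kernel $\Exp{-\beta U(q)-\beta V(q,q')}$ is continuous and positive on a compact space. Its leading eigenvalue is therefore simple and isolated, with positive continuous left and right eigenfunctions. Under $\lambda_\beta$, the positions form the associated stationary Markov chain and the momenta are independent Gaussians. This gives (i) and analyticity, and the kinetic term gives strict convexity. The difference of the two sides in (ii) is the specific relative entropy of $\mu$ with respect to $\lambda_\beta$. It vanishes only if $\mu$ is Markov with the same transition kernel. That kernel satisfies Doeblin's condition, so it has a unique stationary law, and (iii) is Hoeffding's inequality for such chains~\cite{GO02}, applied to blocks of sites.

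For (iv), let $e=\int E_0\dd\mu$. The strictly convex function $\beta e+\mathsf p(\beta)$ tends to $\infty$ as $\beta\to0$. Halving the momenta in $\mu$ gives a state of finite entropy and of energy less than~$e$. By (ii) for that state, the function also tends to $\infty$ as $\beta\to\infty$. Hence it has exactly one critical point.
\end{proof}

\subsection{The dynamics and its time averages}

The forces are bounded, and are Lipschitz functions of the positions for the supremum distance. By Picard iteration, Newton's equations therefore define a flow $\tau_t^V$ on all of~$\Omega$. We write $\tau_t^{V,N}$ for the flow of $H_N$ on $\Omega_N$. For $V$ and $V'$ in a bounded subset of $C^2$, Gr\"onwall's inequality gives
\begin{equation}\label{eq:gronwall}
 \sup_\omega\sup_i\dist\big((\tau_t^V\omega)_i,(\tau_t^{V'}\omega)_i\big)\le C\Exp{C|t|}\|V-V'\|_{C^1},
\end{equation}
and the same holds for finite chains. If $V$ vanishes on $J_j$, a rotator that starts with $(u,\zeta)\in K_j$ stays in $K_j$ forever and exerts no force on its neighbours.

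For functions on $\Omega_N$, we set
\[
 \Av_T^Vg=\frac1T\int_0^Tg\circ\tau_t^{V,N}\dd t .
\]
By Liouville's theorem, this is a contraction of $L^1(\Omega_N,\mathrm d\omega)$.

\begin{lemma}\label{lem:stable}
Suppose that finitely many $g\in L^1(\Omega_N)$ satisfy $\sum_g\|\Av_T^Vg\|_1<\delta$ for some~$T$. Then there are $T_*$ and a $C^2$-neighbourhood of $V$ such that $\sum_g\|\Av_{T'}^{V'}g\|_1<\delta$ for all $V'$ in this neighbourhood and all $T'\ge T_*$.
\end{lemma}

\begin{proof}
The map $V'\mapsto\Av_T^{V'}g\in L^1$ is continuous. This follows from~\eqref{eq:gronwall} if $g$ is continuous with compact support, and by density in general. Cutting $[0,T']$ into intervals of length $T$ gives $\|\Av_{T'}^{V'}g\|_1\le\|\Av_T^{V'}g\|_1+(T/T')\|g\|_1$.
\end{proof}

\section{Random scatterers}
\label{sec:scat}

In this section and the next, the level $j$ and the length $N$ are fixed, and $J=J_j$. Choose $\theta\in C^\infty(\TT)$ that is zero on $J$, and positive and real analytic on $\TT\setminus J$. Let $v_1,\dots,v_{2n+3}$ be the products of $\theta(u)$ with the functions $1$, $\cos2\pi q^{(l)}$ and $\sin2\pi q^{(l)}$, where $q^{(l)}$ runs over the $n+1$ angles of~$q$. Their gradients span $\rr^{n+1}$ wherever $u\notin J$. Put $\Vv=\{\pm v_1,\dots,\pm v_{2n+3}\}$.

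\begin{lemma}\label{lem:nd}
Every smooth $V$ that vanishes near $J$ is a $C^k$-limit of smooth potentials $\tV$ that vanish on $J$ and satisfy:
\begin{description}
\item[ND] whenever $u,u'\notin J$, the vectors $\partial_q^\alpha\nabla_{q'}\tV(q,q')$ with $|\alpha|\ge1$ span $\rr^{n+1}$.
\end{description}
\end{lemma}

\begin{proof}
Approximate the smooth function $V(q,q')/(\theta(u)\theta(u'))$ in $C^k$ by a trigonometric polynomial~$Q$, of degree $D$ say. For small $\delta>0$, set
\[
 \tV(q,q')=\theta(u)\Big(\theta(u')Q(q,q')+\delta\sum_m\cos\big(2\pi(D+m)q^{(1)}\big)v_m(q')\Big).
\]
Suppose that a vector $\mathbf e$ is orthogonal to all the vectors in (ND) at $(q,q')$. The function $\mathbf e\cdot\nabla_{q'}\tV(\,\cdot\,,q')$ is analytic on the connected set $\{u\notin J\}$, so it is constant there. The constant is zero, since $\theta$ vanishes at the boundary. Dividing by $\theta(u)$ and comparing Fourier coefficients gives $\mathbf e\cdot\nabla v_m(q')=0$ for all~$m$. Hence $\mathbf e=0$.
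\end{proof}

Fix such a $\tV$. Let $\tH_N$ and $\tW_N$ be the corresponding energies, and let $\Li$ be the Hamiltonian vector field of $\tH_N$. Choose $\chi\in C^\infty(\TT)$ with support in $(r_{j+1},r_j)$ and equal to $1$ near $\overline{I_j}$. Choose also a nonzero, nonnegative, smooth radial function $\phi$ on $\rr^n$ with support in the open ball of radius~$\frac12$. All parameters are powers of a small length~$\ell$:
\[
 h=\ell^{k+1},\qquad\Lambda=\ell^{2k+5},\qquad\varrho=\Lambda\ell^{1-n},\qquad T=\ell^{-4k-10}.
\]
They are chosen so that
\begin{equation}\label{eq:scales}
 \Lambda^2\ell T=\ell,\qquad h\ell\sqrt{\Lambda T}=\ell^{-1/2},\qquad(T/\ell)^2\ell^{n-2}\le\ell .
\end{equation}
In this section, limits are taken as $\ell\to0$ and constants $C$ do not depend on~$\ell$.

Let $\xi$, with law $\PP$, be a Poisson process of \emph{scatterers} $(c,v)\in\TT^n\times\Vv$. The centres $c$ have intensity $\varrho$, and the marks $v$ are independent and uniform. Set
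\[
 V^\xi(q,q')=\tV(q,q')+h\chi(u)\sum_{(c,v)\in\xi}\phi\Big(\frac{y-c}\ell\Big)v(q').
\]
The same $\xi$ is used on every bond, and a single realization will eventually be fixed. The potential $V^\xi$ is smooth and vanishes near $J_{j+1}$. Call $\xi$ \emph{tame} if no point is within $\ell$ of more than $n$ centres. This fails with probability at most $C\ell^{-n}(\Lambda\ell)^{n+1}=o(1)$. For tame $\xi$,
\begin{equation}\label{eq:small}
 \|V^\xi-\tV\|_{C^k}\le C\ell,\qquad\|V^\xi-\tV\|_{C^1}\le C\ell^k .
\end{equation}
The object of interest is the closed subspace
\[
 \Nn=\Big\{g\in L^1(\Omega_N):\lim_{\ell\to0}\int_{\text{tame}}\|\Av_T^{V^\xi}g\|_1\dd\PP=0\Big\}.
\]

\subsection{Passages of a trapped rotator}

Call a site $i$ \emph{active} if $(u_i,\zeta_i)\in K_j$. This property is preserved by the flow of $V^\xi$, because $\chi$ is constant on $I_j$ while $\tV$ and the marks vanish on~$J$. Fix a site $x<N$, write $y=y_x$ and $\eta=\eta_x$, and let $z$ collect all the other coordinates. When $x$ is active,
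\[
 \tH_N=\kappa+H'(z),\qquad\kappa=\tfrac12|\eta|^2 ,
\]
for a function $H'$ of $z$ alone.

Fix $E_*>0$. Let $\QQ$ be the restriction of $\PP(\mathrm d\xi)\dd\omega$ to the set where $\xi$ is tame, $x$ is active, and the energy of $\omega$ for the potential $V^\xi$ is at most~$E_*$. This measure has bounded mass, and it is invariant under the flow and under the momentum reversal~$\vartheta$. On this set, the vector $\bp$ of all momenta satisfies $|\bp|<R$ for a constant~$R$. A property is \emph{typical} if it holds outside a set of $\QQ$-measure $o(1)$.

An \emph{encounter} at time $t$ is a pair of a site $i$ and a centre $c$ with $\dist(y_i(t),c)\le\ell$. A \emph{passage} is a maximal time interval during which the site $x$ has an encounter with a given centre. At the start of a passage,
\begin{equation}\label{eq:impact}
 c=y+\ell\Big(b+\sqrt{1-|b|^2}\,\frac\eta{|\eta|}\Big),
\end{equation}
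where the impact parameter $b$ lies in the unit ball of $\eta^\perp$. Below, $\mathrm db$ is Lebesgue measure on this ball, $\varpi$ is its total mass, and $\mathrm dv$ is the uniform probability on~$\Vv$.

\begin{lemma}\label{lem:regular}
Typically, $|\eta|>\sqrt\ell$ on $[0,T]$, there is at most one encounter at each time in $[0,T]$, and there is none at times $0$ and~$T$.
\end{lemma}

\begin{proof}
A violation of one of the first two properties entails a violation, with $2\sqrt\ell$ and $2\ell$ in place of $\sqrt\ell$ and $\ell$, at one of $O(T/\ell)$ equally spaced times. At a fixed time, these events have measure $O(\ell^{n/2})$ and $O((\Lambda\ell)^2+\Lambda\ell^{n+1})$ by invariance of~$\QQ$. Both are $o(\ell/T)$ by~\eqref{eq:scales}. An encounter at a fixed time has measure $O(\Lambda\ell)$.
\end{proof}

Let $t_i$, $b_i$ and $v^i$, for $i=1,\dots,M$, be the starting times, impact parameters and marks of the passages in $[0,T]$.

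\begin{lemma}\label{lem:lln}
Typically $M\le C\Lambda T$. If $\Psi(\omega,b,v)$ is a measurable function, possibly depending on $\ell$ but uniformly bounded, then typically
\begin{equation}\label{eq:lln}
 \Big|\sum_{i=1}^M\Psi(\omega(t_i),b_i,v^i)-\Lambda\int_0^T|\eta(t)|\iint\Psi(\omega(t),b,v)\dd b\dd v\dd t\Big|\le\ell^{1/4}\,h\ell\Lambda T .
\end{equation}
\end{lemma}

\begin{proof}
We compare the dynamics with a model in which the site $x$ only meets new scatterers.

\step{Step 1: The Markovian model.} The initial condition is distributed according to Lebesgue measure on $\{x\text{ active},|\bp|<R\}$. The bonds other than $(x,x+1)$ carry the potential $V^{\xi'}$, where $\xi'$ is independent with law~$\PP$. The point $y$, lifted to $\rr^n$, moves in a straight line and starts a passage at rate $\varpi\Lambda$ per unit length. At that moment we draw $b$ and $v$ uniformly, define $c$ by~\eqref{eq:impact}, and add $h\phi((y-c)/\ell)v(q_{x+1})$ to the Hamiltonian. When $y$ leaves the ball of radius $\ell$ around $c$, this term is removed and free flight resumes. Let $\QQ'$ be the resulting measure on trajectories.

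In both this model and the true one, we stop at time $T$, or earlier if $|\eta|\le\sqrt\ell$ or $|\bp|\ge R$. Under $\QQ'$, the stopped path of $y$ has length at most $RT$ and curvature at most $Ch\ell^{-2}\le C\ell$. In particular, each passage has length at most~$3\ell$. The number of passages is dominated by a Poisson variable of mean $\varpi\Lambda RT$, so $M\le C\Lambda T$ outside a set of $\QQ'$-measure $o(1)$.

\step{Step 2: Absence of recollisions.} Call a stopped trajectory \emph{simple} if, in $\TT^n$,
\begin{enumerate}[(a)]
\item the path of $y$ is at distance more than $2\ell$ from the paths of all $y_i$ with $i\ne x$;
\item any two points of the path of $y$ separated by an arc of length at least $\frac14$ are at distance more than~$2\ell$.
\end{enumerate}
We claim that the other trajectories have $\QQ'$-measure $o(1)$.

Translating $y(0)$ translates the path of $y$ and changes nothing else. The differences between a point of the path of some $y_i$ and a point of the path of $y$ are covered by $C(T/\ell)^2$ balls of radius~$\ell$. Since $y(0)$ is uniform, (a) fails on a set of measure at most $C(T/\ell)^2\ell^n$.

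If (b) fails, there are arclength parameters $s,s'\in\ell\zz$ with $s'-s\ge\frac15$ such that the corresponding points $Y,Y'\in\rr^n$ of the path satisfy $\dist(Y'-Y,\zz^n)\le4\ell$. There are $O((T/\ell)^2)$ such pairs. By~\eqref{eq:scales}, it suffices to bound the measure of this event by $C\ell^{n-2}$ for each pair.

Since $\phi$ is radial, $\QQ'$ is invariant under rotating the whole path of $y$ about $y(0)$, with $z(\cdot)$ unchanged. Thus $Y'-Y$ is uniform on a sphere, given its length~$r$. If $r\ge\frac12$, there are at most $Cr^{n-1}$ lattice points within distance $1$ of that sphere. Hence $Y'-Y$ is within $4\ell$ of $\zz^n\setminus\{0\}$ on a set of measure at most $C\ell^{n-1}$.

It remains to treat the event $|Y'-Y|\le4\ell$. Beyond the parameter $s$, let $\psi$ be the angle between $y-Y$ and~$\eta$. It starts from $0$, and its derivative in arclength is at most the curvature. So it does not increase in free flight, and it increases by at most $C\ell^2$ in a passage. Let $\varsigma$ be the first end of a passage at which $\psi\ge\pi/4$. Up to $\varsigma$, or throughout if there is no such time, we have $\psi\le\pi/3$. Thus $|y-Y|$ grows at rate at least $\frac12$ in arclength, and $y$ cannot return before~$\varsigma$. By time $\varsigma$ it has covered a length at least $\pi/(4C\ell)\ge2$ since~$s$. Hence $|y-Y|\ge1$, and $Y$ is at distance at least $\frac12$ from the line $y+\rr\eta$.

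Given $\xi'$ and the past up to $\varsigma$, the law of the future is invariant under rotations about this line. Rotating $Y'$ is equivalent to rotating $Y$ the other way, which spreads $Y$ uniformly over an $(n-2)$-sphere of radius at least~$\frac12$. The conditional probability of $|Y'-Y|\le4\ell$ is therefore at most $C\ell^{n-2}$. This proves the claim.

\step{Step 3: Comparison.} The \emph{record} of a stopped trajectory consists of its initial condition, the sequence of the $M$ scatterers encountered by the site $x$, and the set of the $M'$ scatterers encountered by the other sites. In either model, the record determines the trajectory. Let $\mathcal T$ and $\mathcal T'$ be the $\ell$-neighbourhoods in $\TT^n$ of the path of $y$ and of the paths of the other~$y_i$. Let $l$ be the total length of the free flights.

In~\eqref{eq:impact}, the map from the length of the preceding flight and $\ell b$ to the centre $c$ has Jacobian~$1$, and $\Lambda=\varrho\ell^{n-1}$. So, with respect to
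\[
 \mathrm d\omega\otimes(\varrho\dd c\dd v)^{\otimes M}\otimes\frac1{M'!}(\varrho\dd c\dd v)^{\otimes M'},
\]
the records of the Markovian model have density $\exp(-\varpi\Lambda l-\varrho|\mathcal T'|)$. Here we have used the Mecke formula~\cite[Ch.~4]{LP17} for~$\xi'$.

Consider a simple Markovian trajectory. By (a), no scatterer is encountered both by $x$ and by another site. By (b), the site $x$ can be within $\ell$ of a centre $c$ only within arclength $\frac14$ of the start of the corresponding passage. On that arc, $|y-c|^2$ is strictly convex in arclength by the curvature bound, so there is no second visit. Consequently, the trajectory solves the true equations of motion for every $\xi$ that contains the recorded scatterers and has no other centre in $\mathcal T\cup\mathcal T'$. By the Mecke formula, the same record has density $\exp(-\varrho|\mathcal T|-\varrho|\mathcal T'|)$ under $\PP(\mathrm d\xi)\dd\omega$.

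The set $\mathcal T$ is covered by cylinders around the free flights and by $M+2$ balls of radius~$2\ell$. Hence
\[
 \varrho|\mathcal T|\le\varpi\Lambda l+C(M+2)\Lambda\ell=\varpi\Lambda l+O(\ell)
\]
when $M\le C\Lambda T$. On a set of records that carries all but $o(1)$ of the mass of $\QQ'$, the true density is thus at least $1-o(1)$ times the Markovian one. The two measures have the same total mass when both start from $\{x\text{ active},|\bp|<R\}$. So the two laws of the record differ by $o(1)$ in total variation.

\step{Step 4: Conclusion.} Under $\QQ'$, the stopped difference in~\eqref{eq:lln} is a martingale if the time integral is restricted to the free flights. Its second moment is at most $C\Lambda T$. The passages contribute $O(M\Lambda\ell)=o(1)$ to the integral. By~\eqref{eq:scales}, the right-hand side of~\eqref{eq:lln} equals $\ell^{-1/4}\sqrt{\Lambda T}$. Chebyshev's inequality therefore gives the stopped estimate outside a set of $\QQ'$-measure $o(1)$. Step~3 transfers it, and the bound on~$M$, to~$\QQ$. By Lemma~\ref{lem:regular}, a typical trajectory is not stopped before~$T$.
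\end{proof}

\subsection{Exchange of energy with the neighbour}

Let $\mathcal D_x$ be the set of smooth functions $f(E,z)$ with compact support in $\{x\text{ active},\ E>H'(z)\}$. We regard them as functions on $\Omega_N$ by substituting $E=\tH_N$. Then $\Li$ acts on $z$ at fixed~$E$. For $v\in\Vv$, we also let
\[
 \mathcal X_v=-\nabla v(q_{x+1})\cdot\partial_{p_{x+1}}
\]
act on $z$ at fixed~$E$. This is a kick to the site $x+1$, paid for by~$\kappa$. We abbreviate $v(q_{x+1})$ to~$v$.

Consider a passage that starts from $\omega$, with $|\eta|>\sqrt\ell$ and $|\bp|<R$, through a single scatterer with data $(b,v)$. Let $z^+$ be the value of $z$ at its end. Let $z^0=z^0(\omega,b)$ be the value that $z^+$ would take if the mark were zero.

\begin{lemma}\label{lem:passage}
There are bounded functions $A_1$ and $A_2$ of $|b|$, with $\int A_1\dd b>0$, such that every $f\in\mathcal D_x$ satisfies
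\[
 f(E,z^+)-f(E,z^0)=h\ell\Big(\frac{A_1}{|\eta|}\mathcal X_vf+\frac{A_2}{|\eta|^3}\,v\,\Li f\Big)(\omega)+o(h\ell),\qquad E=\tH_N(\omega),
\]
uniformly in $\omega$, $b$ and~$v$.
\end{lemma}

\begin{proof}
The passage lasts $O(\sqrt\ell)$, and $E-H'(z)$ is bounded below on the support of~$f$. So all terms vanish unless $|\eta|$ exceeds a positive constant, which we now assume. Use the rescaled position $Y=(y-c)/\ell$ and time $s=|\eta|t/\ell$, where $\eta$ denotes the initial value. Then
\[
 Y''=-h|\eta|^{-2}\big(v+O(\ell)\big)\nabla\phi(Y).
\]
On bounded intervals, $Y=Y_0+h|\eta|^{-2}vY_1+o(h)$, where $Y_0$ is the straight line and $Y_1''=-\nabla\phi(Y_0)$ with zero initial data. If $|b|\ge\frac12$, the line misses the support of $\phi$ and we take $A_1=A_2=0$. Otherwise it leaves the unit ball with uniform transversality. The duration of the passage is then changed by $h\ell|\eta|^{-3}vA_2+o(h\ell)$, where $A_2$ is the value of $-Y_0\cdot Y_1/(Y_0\cdot Y_0')$ at the unperturbed exit time. This gives the second term.

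Meanwhile $z$ follows the vector field $\Li+h\phi(Y)\mathcal X_v$ for a time $O(\ell)$. This displaces it from its unperturbed position by $h\ell|\eta|^{-1}A_1\mathcal X_v+o(h\ell)$, where $A_1=\int\phi(Y_0(s))\dd s$. Finally, $\int A_1\dd b=\int\phi>0$.
\end{proof}

\begin{proposition}\label{prop:N}
The space $\Nn$ contains $\Li f$ for every $f\in C_c^\infty(\Omega_N)$. Moreover, there is a constant $c_0$ such that it contains
\[
 \mathcal X_vf+c_0\,\kappa^{-1}v\,\Li f
\]
for all $x<N$, $v\in\Vv$ and $f\in\mathcal D_x$.
\end{proposition}

\begin{proof}
By~\eqref{eq:small}, $\Li f$ differs by $o(1)$ in $L^1$ from the derivative of $f$ along the flow of $V^\xi$. The time average of that derivative has norm at most $2\|f\|_1/T$. This proves the first claim.

For the second, take $E_*$ so large that $f=0$ for $E>E_*-1$. The function in question is bounded, and for tame $\xi$ its time average vanishes outside the set that defines~$\QQ$. It therefore suffices to show that this average is typically $o(1)$.

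Let $\iota\colon\Vv\to\{0,\pm1\}$ equal $\pm1$ at $\pm v$ and $0$ elsewhere. By Lemma~\ref{lem:regular}, each passage typically involves a single scatterer, and $\tH_N$ equals the conserved energy $E$ at both of its ends. Consider
\[
 \Sigma^0=\sum_i\iota(v^i)f(E,z_i^0),\qquad\Sigma^+=\sum_i\iota(v^i)f(E,z_i^+).
\]
Since $\int\iota\dd v=0$, Lemma~\ref{lem:lln} shows that typically $\Sigma^0=o(h\ell\Lambda T)$. The map $\omega\mapsto\vartheta\omega(T)$ preserves $\QQ$ and exchanges the two ends of each passage. It turns $\Sigma^+$ into $\sum_i\iota(v^i)f(\vartheta\omega(t_i))$. So typically $\Sigma^+=o(h\ell\Lambda T)$ as well.

We subtract the two sums and use Lemma~\ref{lem:passage} and $M\le C\Lambda T$. Both $\iota$ and the leading term in that lemma are odd in the mark. Hence, typically,
\[
 \sum_i\one_{\{v^i=\pm v\}}\Big(\frac{A_1(|b_i|)}{|\eta|}\mathcal X_vf+\frac{A_2(|b_i|)}{|\eta|^3}\,v\,\Li f\Big)(\omega(t_i))=o(\Lambda T).
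\]
A third application of Lemma~\ref{lem:lln} turns this sum into a time integral. We obtain the claim with $c_0=\int A_2\dd b\big/\big(2\int A_1\dd b\big)$.
\end{proof}

\section{Approximate ergodicity of the segments}
\label{sec:erg}

Call a site \emph{passive} if $(u,\zeta)\in\bigcup_{i>j}K_i$, and \emph{trapped} if it is active or passive. Call it \emph{free} if its state lies in the open set
\[
 \Mm=\{u\notin J\}\cup\{\tfrac12\zeta^2+w(u)>0\}\subset T^*X .
\]
Up to a null set, every site is active, passive or free, and the flow of $\Li$ preserves these labels. A free rotator with $u\in J$ does not interact with its neighbours, and it crosses $J$ in finite time with $\zeta\ne0$.

A \emph{segment} is a maximal interval of sites $S=\{x,\dots,x+L\}$, with $L\ge1$, in which $x$ is active and the other sites are free. We call $x$ its \emph{head} and the other $L=L_S$ sites its \emph{tail}. Its energy is
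\[
 E_S=\kappa_x+\tH_L(\omega_{x+1},\dots,\omega_{x+L}),\qquad\kappa_x=\tfrac12|\eta_x|^2 .
\]
Let $d_j=\max_J|w|$ and $C_*=2+4\|U\|_\infty+8\|\tV\|_\infty$. The segment is \emph{warm} if
\begin{equation}\label{eq:warm}
 \tW_L(q_{x+1},\dots,q_{x+L})+d_jL+C_*<E_S .
\end{equation}

\begin{lemma}\label{lem:connected}
For every $E$, the points of $\{\omega\in\Mm^L:\tH_L<E\}$ at which $\tW_L+d_jL+C_*<E$ lie in a single connected component of that set.
\end{lemma}

\begin{proof}
Let $X^\circ=\{q\in X:u\notin J\}$, which is connected. Fix $q^*\in(X^\circ)^L$ at which $\tW_L$ is within $1$ of its infimum over $(X^\circ)^L$.

Start from a point as in the statement. Move each rotator with $u\in J$ along its own motion until it has just left~$J$. This keeps $\tH_L<E$ and raises $\tW_L$ by at most $d_jL+1$. Next, scale the momenta down to zero. Finally, move the positions $q_i$ to $q_i^*$ within $X^\circ$, one at a time from left to right. For any intermediate position $q'$ of the site~$i$,
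\[
 \tW_L(q^*_{<i},q',q_{>i})+\tW_L(q_{<i},q',q^*_{>i})\le\tW_L(q)+\tW_L(q^*)+4\|U\|_\infty+8\|\tV\|_\infty .
\]
The second term on the left is at least $\tW_L(q^*)-1$. So the first term stays below~$E$.
\end{proof}

A \emph{pattern} $P$ is a labelling of the sites $1,\dots,N$ as active, passive or free, together with a choice of some of its segments, which we call \emph{selected}. We attach the following objects to it.
\begin{itemize}
\item $A_P$ is the set of sites that are not in the tail of a selected segment.
\item $G_P\subset\Omega_N$ is the set of configurations that have the given labels and whose selected segments are warm.
\item $\pi_P(\omega)$ is the list of $(E_S,u_x,\zeta_x)$ for the selected segments $S$, with head $x$, and of $\omega_i$ for the sites outside them. On $G_P$, the total energy $\tH_N$ is a function of~$\pi_P$.
\end{itemize}
A function is \emph{radial} if, for each selected head $x$, it depends on $(y_x,\eta_x)$ only through~$|\eta_x|$.

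The image of $\one_{G_P}\dd\omega$ under $\pi_P$ has, on its range, the Lebesgue density $\prod_SD_{L_S}(E_S)$. The product is over the selected segments, and
\begin{equation}\label{eq:D}
 D_L(E)=c_n\int_{\Mm^L}(E-\tH_L)_+^{n/2-1}\,\one_{\{\tW_L+d_jL+C_*<E\}}\dd\omega
\end{equation}
with a constant $c_n>0$. For $g\in L^1$ that vanishes outside $G_P$, let $\bar g$ be its average over the fibres of $\pi_P$ in~$G_P$. That is, if $\hat g$ is the density of the image of $g\dd\omega$ under $\pi_P$, then
\begin{equation}\label{eq:gbar}
 \bar g=\one_{G_P}\,\frac{\hat g\circ\pi_P}{\prod_SD_{L_S}(E_S)} .
\end{equation}

\begin{proposition}\label{prop:erg}
If $g\in L^1(\Omega_N)$ is radial and vanishes outside $G_P$, then $g-\bar g\in\Nn$.
\end{proposition}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that $\int(g-\bar g)F_0\dd\omega=0$ for every $F_0\in L^\infty$ that annihilates~$\Nn$. Let $F$ be the average of $F_0$ over $y_x$ and the direction of $\eta_x$, for all selected heads~$x$. Since $g-\bar g$ is radial, it is enough to prove that $F$ is almost everywhere on $G_P$ a function of~$\pi_P$.

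On configurations with the labels of $P$, we use as coordinates for radial functions the energies $E_S$ and all variables other than the $(y_x,\eta_x)$ of the selected heads. They range over an open set $O$, on which all $\kappa_x>0$. Lebesgue measure acquires a density proportional to $\mathsf m=\prod_x\kappa_x^{n/2-1}$. In these coordinates $\Li$ is divergence free, and it preserves $O$, every $E_S$ and every~$\kappa_x$. Derivatives of $F$ are taken in the sense of distributions on~$O$.

\step{Step 1: The first site of a tail.} The first part of Proposition~\ref{prop:N} gives $\Li F=0$. Let $x$ be a selected head. Test functions on $O$ belong to $\mathcal D_x$, and $\mathcal X_v$ leaves every $E_S$ fixed. The second part of Proposition~\ref{prop:N}, together with $\Li F=0$, therefore gives
\[
 \mathcal X_v(\mathsf mF)=-c_0\,\kappa_x^{-1}(\Li v)\,\mathsf mF .
\]
Time averages preserve integrals, so the constant $1$ also annihilates~$\Nn$. The same identity thus holds with $1$ in place of~$F$. Comparing the two gives $\mathcal X_vF=0$ for all $v\in\Vv$. Hence, for $i=x+1$,
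\begin{equation}\label{eq:dp}
 \partial_{p_i}F=0\quad\text{on }O\cap\{u_i\notin J\}.
\end{equation}

\step{Step 2: If~\eqref{eq:dp} holds for a site $i$ of the tail, then $F$ is locally independent of $\omega_i$ on all of~$O$.} Since $[\partial_{p_i},\Li]=\partial_{q_i}$, this is true where $u_i\notin J$.

Next take a point of $O$ with $u_i\in\partial J$, and a small product neighbourhood of it. On the side $u_i\notin J$, the function $F$ equals a function $F'$ of the coordinates other than~$\omega_i$. On such functions $\Li$ acts as $\Li'+\Li''(q_i)$, where $\Li'$ does not involve $\omega_i$ and $\Li''(q_i)$ describes the forces that the site $i$ exerts on its neighbours. We have $(\Li'+\Li''(q_i))F'=0$ for $u_i\notin J$, and $\Li''(q_i)=0$ for $u_i\in J$. Letting $u_i$ tend to $\partial J$ gives $\Li'F'=0$. So $\Li F'=0$ on the whole neighbourhood. The function $F-F'$ is then invariant under the local flow, and it vanishes on one side of a hypersurface. The flow is transversal to that hypersurface because $\zeta_i\ne0$. Hence $F=F'$ near the given point.

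Finally, as long as $u_i$ is in the interior of $J$, the flow is the product of a flow for $\omega_i$ and a flow for the other coordinates. It therefore transports local independence of~$\omega_i$. Since a free rotator reaches $\partial J$, the claim follows.

\step{Step 3: Induction along the tail.} Let $i>x+1$ be a site of the tail, and suppose that $F$ is locally independent of $\omega_{x+1},\dots,\omega_{i-1}$. Applying $\partial_{q_{i-1}}^\alpha$ to $\Li F=0$ gives
\[
 \partial_{q_{i-1}}^\alpha\nabla_{q_i}\tV(q_{i-1},q_i)\cdot\partial_{p_i}F=0,\qquad|\alpha|\ge1 .
\]
By (ND), $\partial_{p_i}F=0$ where $u_{i-1},u_i\notin J$. If $u_{i-1}\in J$, we move $\omega_{i-1}$ alone along its own motion until it has just left~$J$. This path stays in $O$, and $F$ does not depend on $\omega_{i-1}$ in a neighbourhood of it. So~\eqref{eq:dp} holds for~$i$, and Step~2 continues the induction.

\step{Step 4: Conclusion.} All derivatives of $F$ in the selected tails vanish on~$O$. By Fubini's theorem, $F$ is almost everywhere constant on each connected component of almost every fibre of $\pi_P$ in~$O$. By Lemma~\ref{lem:connected}, $G_P$ meets at most one component of each fibre.
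\end{proof}

\section{Approach to thermal equilibrium}
\label{sec:main}

\subsection{Construction of the potential}
\label{ssec:construction}

Let $\gamma$ be the probability measure on $T^*X$ under which $q$ is uniform and $p$ is an independent standard Gaussian. Fix finite partitions $\mathcal P_1,\mathcal P_2,\dots$ of $T^*X$ into sets of positive measure, each refining the previous one, that together generate the Borel sets. Fix also an enumeration of the pairs of rational numbers, and put $N_j=\lceil a_{j+2}^{-3}\rceil$.

We construct smooth potentials $V_j$ that vanish near $J_{j+1}$, times $T_j$ and tolerances $\delta_j>0$. We start from $V_0$, $T_0=0$ and $\delta_0=\epsilon_0$. At stage $j\ge1$, Lemma~\ref{lem:nd} provides $\tV_j$ with $\|\tV_j-V_{j-1}\|_{C^k}\le\delta_{j-1}/4$. We apply Sections~\ref{sec:scat} and~\ref{sec:erg} at level $j$, with $\tV=\tV_j$ and $N=N_j$.

Consider the following data: a pattern $P$, a cell $\mathsf C=\mathsf C_1\times\dots\times\mathsf C_N$ of $\mathcal P_m^N$ with $m\le j$, and one of the first $j$ rational pairs $(\sigma,\bar e)$. There are finitely many such data. Set
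\[
 \Gamma_P=\Big\{\omega\in G_P:\prod_SD_{L_S}(E_S)\ge\Exp{\sigma N},\ \tH_N\le\bar eN\Big\}.
\]
Let $g=g_{P,\mathsf C}$ be $\one_{\Gamma_P}$ times the Lebesgue density of
\[
 \bigotimes_{i\in A_P}\gamma\ \otimes\ \bigotimes_{i\notin A_P}\gamma(\,\cdot\,|\mathsf C_i).
\]
The function $g$ is radial. Under this product measure, conditionally on the selected tails, the components of $\pi_P$ are independent with uniform, Gaussian or shifted Gamma densities. These are all at most $1$, so $\hat g\le1$. Within $G_P$, the set $\Gamma_P$ is defined by conditions on~$\pi_P$. Hence~\eqref{eq:gbar} gives
\begin{equation}\label{eq:gbound}
 0\le\bar g\le\Exp{-\sigma N}\one_{\Gamma_P}.
\end{equation}

By Proposition~\ref{prop:erg}, each $g-\bar g$ lies in~$\Nn$. For small $\ell$, there is therefore a tame $\xi$ such that $V_j:=V^\xi$ satisfies $\|V_j-\tV_j\|_{C^k}\le\delta_{j-1}/4$ and $\sum\|\Av_T^{V_j}(g-\bar g)\|_1<\Exp{-N^2}$. The sum runs over all the data. By Lemma~\ref{lem:stable} and~\eqref{eq:gronwall}, we can choose $T_j\ge T_{j-1}+1$ and then $\delta_j\le\delta_{j-1}/2$ so that $\|V'-V_j\|_{C^k}\le\delta_j$ implies
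\begin{align}
 \sum\|\Av_T^{V'}(g-\bar g)\|_1&<\Exp{-N_j^2}&&\text{for all }T\ge T_j,\label{eq:late}\\
 \sup_{\omega\in\Omega}\sup_i\dist\big((\tau_t^{V'}\omega)_i,(\tau_t^{V_j}\omega)_i\big)&\le1/j&&\text{for all }0\le t\le T_j.\label{eq:early}
\end{align}
This completes stage~$j$.

The limit $V=\lim_jV_j=\lim_j\tV_j$ exists in $C^k$. Both $V$ and all $V_i$ with $i>j$ are within $\delta_j$ of~$V_j$. From now on $H_N$, $E_0$ and $\lambda_\beta$ refer to this~$V$, and $\mu_t=\mu\circ(\tau_t^V)^{-1}$. As $j\to\infty$, the constant $C_*$ stays bounded and $d_j\to0$.

\subsection{Convergence of admissible states}

We need to know that admissible states contain enough trapped rotators, and that a segment with the right energy has the right phase volume.

\begin{lemma}\label{lem:traps}
Let $\mu$ be admissible and $m_j=\lfloor a_j^{-2}\rfloor$. With $\mu$-probability tending to $1$ as $j\to\infty$, some site in $\{1,\dots,m_j\}$ is in $K_j$, and no site in $\{-m_j,\dots,m_j\}$ is in $\bigcup_{i>j}K_i$.
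\end{lemma}

\begin{proof}
Let $c$ and $B$ be as in Definition~\ref{def:adm}, and let $B_i$ be the translate of $B$ that is measurable with respect to the sites before~$i$. For large $j$ we have $K_j\subset[-c,c]^2$, so
\[
 \prod_{i=1}^m\one_{\{(u_i,\zeta_i)\notin K_j\}}\,(1-ca_j)^{-\one_{B_i}}
\]
is a supermartingale in~$m$. The probability that none of the first $m_j$ sites is in $K_j$ is therefore at most
\[
 (1-ca_j)^{m_j\mu(B)/2}+\mu\Big\{\sum_{i=1}^{m_j}\one_{B_i}<\tfrac12m_j\mu(B)\Big\}.
\]
The first term tends to $0$, and so does the second by the ergodic theorem. By~\eqref{eq:areas} and the entropy inequality~\eqref{eq:entineq}, a given site is in $\bigcup_{i>j}K_i$ with probability $O(a_j^3)=o(1/m_j)$.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $\beta>0$ and $\sigma'<s(\lambda_\beta)$. There are $e'<e(\beta)$ and $L_0$ such that, at every level $j\ge L_0$, we have $D_L(E)\ge\Exp{\sigma'L}$ for all $L\ge L_0$ and $E\ge e'L$.
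\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gibbs}, $s(\lambda_\beta)=\beta e(\beta)+\mathsf p(\beta)$ is continuous and $e(\beta)$ is strictly decreasing. Choose $\beta'>\beta$ and $\delta>0$ such that $s(\lambda_{\beta'})-\beta'\delta>\sigma'$ and $e':=e(\beta')+2\delta<e(\beta)$.

Let $\mathcal Y\subset\Omega_L$ be the set where $|H_L-e(\beta')L|\le\delta L$ and the kinetic energy is at least $L/\beta'$. By Lemma~\ref{lem:gibbs}(i) and the ergodic theorem, $\lambda_{\beta',L}(\mathcal Y)\to1$. Hence, for large $L$,
\[
 \vol\mathcal Y\ge\tfrac12Z_L(\beta')\,\Exp{\beta'(e(\beta')-\delta)L}\ge C^{-1}\Exp{(s(\lambda_{\beta'})-\beta'\delta)L}.
\]
At every site, apply the map $u\mapsto r_j+(1-2r_j)u$ from $(0,1)$ onto $\TT\setminus J_j$. It moves points by at most~$r_j$. The image of $\mathcal Y$ lies in $\Mm^L$ and has volume $(1-2r_j)^L\vol\mathcal Y$. If $j$ and $L$ are large, then on this image $\tH_L\le e'L-1\le E-1$ and $E-\tW_L\ge L/\beta'>d_jL+C_*$. The integrand in~\eqref{eq:D} is at least $1$ there, and the claim follows.
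\end{proof}

\begin{theorem}[Approach to thermal equilibrium]\label{thm:main}
Let $k\ge2$, $n\ge8k+25$ and $X=\TT^n\times\TT$. Let $U_0$ and $V_0$ be smooth potentials that vanish near $\{0\}$, and let $\epsilon_0\in(0,1)$. There are $U\in C^\infty(X)$ and $V\in C^k(X\times X)$, within $\epsilon_0$ of $U_0$ and $V_0$ in $C^k$, with the following property.

Let $\mu$ be any admissible state, and let $\beta>0$ be determined by $\int E_0\dd\lambda_\beta=\int E_0\dd\mu$. Then $\mu_t\to\lambda_\beta$ weakly as $t\to\infty$ along a set of times of density one. In particular, for every bounded continuous $f$ on~$\Omega$,
\begin{equation}\label{eq:main}
 \lim_{T\to\infty}\frac1T\int_0^T\Big|\int f\dd\mu_t-\int f\dd\lambda_\beta\Big|\dd t=0 .
\end{equation}
\end{theorem}

\begin{proof}
We take $U$ from Section~\ref{ssec:space} and $V$ from Section~\ref{ssec:construction}. It suffices to prove~\eqref{eq:main} for bounded, local, Lipschitz~$f$. Indeed, countably many such functions determine weak convergence. Moreover, a bounded nonnegative function whose Ces\`aro means tend to $0$ tends to $0$ along a set of density one. We apply this to a weighted sum of the integrands in~\eqref{eq:main}.

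Fix such an $f$ and $\delta>0$. Given $T$, let $j$ be such that $T_j\le T<T_{j+1}$. Write $N=N_j$, $\tau_t=\tau_t^{V_{j+1},N}$ and $\Av_T=\Av_T^{V_{j+1}}$. Segments and patterns refer to level $j$, and $o(1)$ refers to $j\to\infty$.

\step{Step 1: Reduction to a finite chain.} By translation invariance and~\eqref{eq:early} at stage $j+1$,
\[
 \int f\dd\mu_t=\int f_N\circ\tau_t^{V_{j+1}}\dd\mu+o(1),
\]
uniformly in $t\le T$. By Lemma~\ref{lem:traps}, with probability $1-o(1)$ there is a site in $K_{j+2}$ among the first $m_{j+2}$ sites of $\{1,\dots,N\}$, and another among the last $m_{j+2}$. Since $V_{j+1}$ vanishes on $J_{j+2}$, the infinite and the finite chain evolve identically between these two sites. As $m_{j+2}=o(N)$, we may replace $\tau_t^{V_{j+1}}$ by $\tau_t$. Hence, with $\mathcal B=\{|f_N-\int f\dd\lambda_\beta|>\delta\}\subset\Omega_N$,
\begin{equation}\label{eq:reduction}
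 \frac1T\int_0^T\Big|\int f\dd\mu_t-\int f\dd\lambda_\beta\Big|\dd t\le\delta+2\|f\|_\infty\int\Av_T\one_{\mathcal B}\dd\mu^N+o(1).
\end{equation}
It remains to show that the last integral tends to~$0$.

\step{Step 2: Choice of constants.} By Lemma~\ref{lem:gibbs}(iii), $\lambda_{\beta,N}(\mathcal B)\le\Exp{-cN}$ for some $c>0$. Let $\epsilon\in(0,c/5)$. Choose rational $\sigma$ and $\bar e$, and a real $\sigma'$, with
\[
 s(\lambda_\beta)-\epsilon<\sigma<\sigma'<s(\lambda_\beta),\qquad e(\beta)<\bar e<e(\beta)+\epsilon/\beta .
\]
Let $e'$ and $L_0$ be given by Lemma~\ref{lem:volume}, and let $m$ be given by Lemma~\ref{lem:coarse} for this~$\epsilon$. Let $1/\Theta$ be the smallest $\gamma$-measure of a cell of $\mathcal P_m$. Finally, choose $\alpha>0$ with $\alpha\ln(2\Theta)\le\epsilon$ and $\sigma'-\alpha|\sigma'|\ge\sigma$. None of these depends on~$j$. For large $j$, both $m$ and $(\sigma,\bar e)$ are among the data of stage~$j$.

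\step{Step 3: The initial configuration.} Call a segment \emph{good} if it is warm, $L_S\ge L_0$ and $E_S\ge e'L_S$. We claim that, in the infinite chain, the origin lies in the tail of a good segment contained in $\{-m_j,\dots,m_j\}$ with $\mu$-probability $1-o(1)$.

For any fixed $L$, the probability that some site in $\{-L,\dots,L\}$ is trapped tends to~$0$. Together with Lemma~\ref{lem:traps}, this puts the origin in the tail of a segment inside $\{-m_j,\dots,m_j\}$, both of whose ends tend to infinity in probability. By the ergodic theorem and $\tV_j\to V$, the energy per site of this tail tends to $e(\beta)>e'$. Its kinetic energy per site tends to $\frac12\int|p_0|^2\dd\mu>0$. Since $d_j\to0$, this gives~\eqref{eq:warm} and proves the claim.

Given a configuration in $\Omega_N$, let $P$ be the pattern with its labels in which the good segments are selected. By the claim and $m_j=o(N)$, the mean of $\#A_P$ is $o(N)$. If $\#A_P\le\alpha N$, Lemma~\ref{lem:volume} gives
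\[
 \prod_SD_{L_S}(E_S)\ge\Exp{\sigma'(N-\#A_P)}\ge\Exp{\sigma N}.
\]
Also $\tH_N\le\bar eN$ with probability $1-o(1)$, by the ergodic theorem. So $\mu^N$ gives mass $1-o(1)$ to the union of the sets $\Gamma_P$ with $\#A_P\le\alpha N$. Below, sums over $P$ are restricted to these patterns.

\step{Step 4: Domination.} At each site of $A_P$, we use $\gamma(\,\cdot\,|\mathsf C_i)\le\Theta\gamma$. Step~3 and Lemma~\ref{lem:coarse} then give
\begin{equation}\label{eq:domination}
 \mu^N\le\mu'+\Exp{\epsilon N}\Theta^{\alpha N}\sum_{P,\mathsf C}\mu^N(\mathsf C)\,g_{P,\mathsf C}\dd\omega ,
\end{equation}
where $\mathsf C$ runs over $\mathcal P_m^N$ and $\mu'$ is a positive measure of mass at most $\epsilon+o(1)$. For any $g\in L^1$, Liouville's theorem yields
\[
 \Big|\int g\,\Av_T\one_{\mathcal B}\dd\omega\Big|=\Big|\int_{\mathcal B}(\Av_Tg)\circ\tau_{-T}\dd\omega\Big|\le\|\Av_Tg\|_1 .
\]
We integrate $\Av_T\one_{\mathcal B}$ against~\eqref{eq:domination} and use~\eqref{eq:late} with $V'=V_{j+1}$. Replacing every $g_{P,\mathsf C}$ by $\bar g_{P,\mathsf C}$ then costs at most $\Exp{\epsilon N}\Theta^{\alpha N}\Exp{-N^2}=o(1)$.

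Every trapped site belongs to $A_P$. So at most $2^{\alpha N}$ of our patterns share a given labelling, and~\eqref{eq:gbound} gives
\[
 \sum_{P,\mathsf C}\mu^N(\mathsf C)\,\bar g_{P,\mathsf C}\le2^{\alpha N}\Exp{-\sigma N}\one_{\{\tH_N\le\bar eN\}} .
\]

\step{Step 5: Conclusion.} The flow $\tau_t$ preserves volume and its own energy, which differs from both $\tH_N$ and $H_N$ by $o(N)$. Hence, for every $t$,
\[
 \vol\big(\tau_t^{-1}\mathcal B\cap\{\tH_N\le\bar eN\}\big)\le\vol\big(\mathcal B\cap\{H_N\le\bar eN+o(N)\}\big)\le\Exp{\beta\bar eN+o(N)}Z_N(\beta)\,\lambda_{\beta,N}(\mathcal B).
\]
The right-hand side is at most $\Exp{(s(\lambda_\beta)+\epsilon-c+o(1))N}$. Collecting the estimates, we find
\[
 \int\Av_T\one_{\mathcal B}\dd\mu^N\le\epsilon+o(1)+\Exp{(4\epsilon-c+o(1))N}=\epsilon+o(1).
\]
Since $\epsilon$ and $\delta$ can be taken arbitrarily small, \eqref{eq:reduction} gives~\eqref{eq:main}.
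\end{proof}

\section{Dynamical equilibrium states}
\label{sec:DES}

Following~\cite[\S5]{PR26}, let $\mathcal S_+(\mu)$ be the set of weak limit points of $T^{-1}\int_0^T\mu_t\dd t$ as $T\to\infty$. We keep the potentials of Theorem~\ref{thm:main}.

\begin{corollary}
Let $\mu$ be admissible, and let $\lambda_\beta$ be the Gibbs state with the same specific energy.
\begin{enumerate}[(i)]
\item We have $\mathcal S_+(\mu)=\{\lambda_\beta\}$. Thus $\mu$ has the property of approach to thermal equilibrium, and no energy is lost in the limit.
\item If $f$ is bounded and continuous and $\int f\dd\mu_t$ does not depend on $t$, then $\int f\dd\mu=\int f\dd\lambda_\beta$. In particular, an admissible stationary state is a Gibbs state.
\item If $\mu\ne\lambda_\beta$ and $\int|p_0|^{2+\delta}\dd\mu<\infty$ for some $\delta>0$, then
\[
 s(\mu_t)=s(\mu)<s(\lambda_\beta)\qquad\text{for all }t\in\rr .
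\]
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from~\eqref{eq:main} and Lemma~\ref{lem:gibbs}(ii). For chains of rotators, \cite[Thm.~4.1]{PR26} states that $s(\mu_t)=s(\mu)$ whenever the kinetic energy has a finite moment of order greater than~$1$. The strict inequality is Lemma~\ref{lem:gibbs}(ii).
\end{proof}

Part (iii) answers Ruelle's question for these chains. The specific entropy is constant along the evolution, and the limit state has the strictly larger entropy of thermal equilibrium.

Our argument uses dimension one in an essential way, since rare trapped sites do not disconnect $\zz^\nu$ for $\nu\ge2$. It uses finite smoothness in~\eqref{eq:scales}: the smoother the scatterers, the longer they take to act, and the more angles are needed to avoid recollisions. We do not know whether the exceptional set of times or the non-nullness assumption can be removed.

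\appendix
\section{Facts on relative entropy}
\label{app:ent}

Let $S(\,\cdot\,|\,\cdot\,)$ denote relative entropy. Let $\mu$ be a state of finite specific energy with $s(\mu)>-\infty$. The sequence $S(\mu^N|\gamma^{\otimes N})$ is superadditive, and it differs from $-S(\mu^N)$ by a finite multiple of~$N$. Hence
\[
 \mathsf h:=\lim_NN^{-1}S(\mu^N|\gamma^{\otimes N})=\sup_NN^{-1}S(\mu^N|\gamma^{\otimes N})<\infty .
\]
In particular, the usual entropy inequality gives, for Borel $A\subset T^*X$ with $0<\gamma(A)<1$,
\begin{equation}\label{eq:entineq}
 \mu^1(A)\le\frac{\mathsf h+\ln2}{\ln(1/\gamma(A))}.
\end{equation}
With the partitions of Section~\ref{ssec:construction}, define the coarse-grained marginal
\[
 \mu^{N,m}=\sum_{\mathsf C\in\mathcal P_m^N}\mu^N(\mathsf C)\bigotimes_{i=1}^N\gamma(\,\cdot\,|\mathsf C_i).
\]

\begin{lemma}\label{lem:coarse}
For every $\epsilon>0$ there is $m$ such that, for all large $N$,
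\[
 \mu^N\big\{\mathrm d\mu^N/\mathrm d\mu^{N,m}>\Exp{\epsilon N}\big\}\le\epsilon .
\]
\end{lemma}

\begin{proof}
The quantity $S(\mu^{N,m}|\gamma^{\otimes N})$ is the relative entropy of the restrictions of $\mu^N$ and $\gamma^{\otimes N}$ to~$\mathcal P_m^N$. It is superadditive in $N$, and it increases to $S(\mu^N|\gamma^{\otimes N})$ as $m\to\infty$; see~\cite[Ch.~15]{Geo}. Its rate $\mathsf h_m$ is thus also a supremum over~$N$. Exchanging the suprema over $N$ and $m$ shows that $\mathsf h_m\to\mathsf h$. Choose $m$ with $\mathsf h-\mathsf h_m<\epsilon^2$. Then
\[
 S(\mu^N|\mu^{N,m})=S(\mu^N|\gamma^{\otimes N})-S(\mu^{N,m}|\gamma^{\otimes N})\le\epsilon^2N-1
\]
for large~$N$. The negative part of $\ln(\mathrm d\mu^N/\mathrm d\mu^{N,m})$ has $\mu^N$-integral at most~$1$. So its positive part has integral at most $\epsilon^2N$, and Markov's inequality concludes the proof.
\end{proof}

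\end{document}
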